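\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\be}{\mathbf e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Coalescence of minimal surfaces in first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that minimal cutsets in first-passage percolation on $\Z^3$ coalesce: when the boundary condition on a cylinder of side $L$ is raised by one unit, only $o(L^2)$ edges of the cutset change. This holds at every slope and at every strength of the disorder, with no assumption on the surface tension. For real-valued surfaces over $\Z^d$ we prove coalescence for $d\le4$, with a polynomial rate for $d\le3$, and we show that it fails for $d\ge5$. The proof turns a bound on energy fluctuations into a statement about two surfaces, by a Gaussian integration by parts with an antisymmetric matrix.
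\end{abstract}
\maketitle

\section{Introduction}

Kesten~\cite{Kesten} introduced a version of first-passage percolation in which surfaces take the place of paths. Give each edge $e$ of $\Z^3$ the capacity $c_e\coloneqq\psi(\xi_e)$, where the $\xi_e$ are independent standard Gaussians. We assume that $\psi$ is a $C^2$ function with values in an interval $[a,b]\subset(0,\infty)$, that $\psi'>0$, and that $(1+|t|)\psi'(t)$ and $\psi''(t)$ are bounded. The uniform law on any such interval is an example.

Fix a slope $z\in\R^2$, and let $\lambda(x)\coloneqq x_3-z_1x_1-z_2x_2$ and $\cC\coloneqq\{1,\dots,L\}^2\times\Z$. A set $U\subset\Z^3$ is \emph{admissible at level} $k\in\Z$ if it differs from $\{\lambda\le k\}$ by a finite subset of $\cC$. Its \emph{cutset} $\partial U$ consists of the edges that meet $\cC$ and have exactly one endpoint in $U$. Let
\begin{equation*}
F_k\coloneqq\min\Bigl\{\sum_{e\in\partial U}c_e:\ U\text{ is admissible at level }k\Bigr\}\,,
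\end{equation*}
and let $U_k$ be the almost surely unique minimizer. The number $F_k$ is a maximal flow, and $U_k$ is the ground state of the disordered Ising ferromagnet with Dobrushin boundary conditions.

\begin{theorem}\label{thm:cut}
For every slope $z$,
\begin{equation*}
\lim_{L\to\infty}L^{-2}\,\E\bigl[|\partial U_0\,\triangle\,\partial U_1|\bigr]=0\,.
\end{equation*}
\end{theorem}

Each cutset has at least $L^2$ edges, so the two share all but a vanishing fraction of them. This happens although $U_1$ has the law of $U_0$ raised by one unit. For constant capacities and $z=0$, the two cutsets would be disjoint. The theorem also covers irregular perturbations. The minimizer for any boundary condition between the levels $-m$ and $m$ lies between $U_{-m}$ and $U_m$, so its cutset contains $\partial U_{-m}\cap\partial U_m$. For fixed $m$, it therefore contains all but $o(L^2)$ edges of $\partial U_0$, even if the boundary condition is chosen after seeing the capacities.

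For planar geodesics, coalescence goes back to Licea and Newman~\cite{LN}. Dembin, Elboim and Peled~\cite{DEP} proved a quantitative form under an assumption on the limit shape. Two geodesics with a common target agree from their first meeting on. Two surfaces can touch and separate any number of times, and we know of no earlier coalescence theorem for minimal surfaces of dimension at least two. The dimension matters: Bassan, Gilboa and Peled~\cite{BGP} showed that, in $\Z^4$ and above, horizontal cutsets are localized when the disorder is weak.

Our starting point is the argument of Benjamini, Kalai and Schramm~\cite{BKS}, in which small influences give a small variance. Armstrong and Bou-Rabee~\cite{AB} iterated it over scales to save a power in the variance of rotationally invariant passage times, and Dembin and Garban~\cite{DG} adapted it to cutsets in tall cylinders. We take the next step for surfaces: a small variance forces neighboring minimizers to coincide.

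\subsection{Real-valued surfaces}

In a related model we can locate the critical dimension and give a rate. Let $\Lambda\coloneqq\{1,\dots,L\}^d$. Let $V$ be even, convex and nonconstant, with bounded second derivative, for example $t^2/2$ or $(1+t^2)^{1/2}$. Let $\eta_v\coloneqq\rho*\xi_v$, where the $\xi_v$ are independent white noises on $\R$ and $\rho\ne0$ is smooth and supported in $[-\frac12,\frac12]$. We assume that the covariance $R(t)\coloneqq\E[\eta_v(0)\eta_v(t)]$ is nonincreasing on $[0,\infty)$. This holds if $\rho$ is even and nonincreasing on $[0,\infty)$.

Fix a boundary condition $\tau:\Z^d\setminus\Lambda\to\R$. For $y\in\R$, let $\varphi^y$ minimize
\begin{equation*}
\sum_{\{u,v\}\cap\Lambda\ne\emptyset}V(\varphi_u-\varphi_v)+\sum_{v\in\Lambda}\eta_v(\varphi_v)
\end{equation*}
over the functions $\varphi:\Z^d\to\R$ equal to $\tau+y$ off $\Lambda$, where the first sum is over edges. For $V(t)=t^2/2$, this is a model of Dembin, Elboim, Hadas and Peled~\cite{DEHP}. Let
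\begin{equation*}
\Delta_L\coloneqq L^{-d}\sum_{v\in\Lambda}\E\bigl[\min\{1,|\varphi^1_v-\varphi^0_v|\}\bigr]\,.
\end{equation*}

\begin{theorem}\label{thm:real}
The following hold uniformly in $\tau$.
\begin{enumerate}
\item If $d\le3$, then $\Delta_L\le CL^{-(4-d)/12}$.
\item If $d=4$, then $\Delta_L\to0$ as $L\to\infty$.
\item If $d\ge5$ and $V(t)=t^2/2$, then $\Delta_L\ge c>0$.
\end{enumerate}
\end{theorem}

The difference $\varphi^1_v-\varphi^0_v$ is nonnegative and has mean one. Thus, for $d\le4$, the surface follows its boundary condition through rare and large jumps. These are the static avalanches of the physics literature~\cite{LW}.

\subsection{Proof overview}

\emph{Step 1 (Section~\ref{sec:prelim}).} If $F$ is a concave function of a standard Gaussian vector, $G$ is another function of it, and $A$ is an antisymmetric matrix, then
\begin{equation}\label{eq:concave}
\bigl|\E[\langle\nabla G,A\nabla F\rangle]\bigr|\le\Var[G]^{1/2}\,\E\bigl[|A\nabla F|^2\bigr]^{1/2}\,.
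\end{equation}
No second derivative of $F$ appears. This is essential, since the Hessian of a minimal energy is singular. When $F$ and $G$ are the energies of two ordered surfaces, their gradients are carried by these surfaces. We let $A$ pair each point, with opposite signs, with the points up to distance $r$ above and below it. For graphs, the left side of~\eqref{eq:concave} then counts the columns in which the gap is positive and at most $r$. Since the mean gap is one, larger gaps have probability at most $1/r$. Hence a variance of smaller order than the area implies coalescence.

\emph{Step 2 (Section~\ref{sec:variance}).} We prove such a variance bound for cutsets, conditionally on the capacities near the boundary. Shifting the capacities in a cube of side $\ell$ changes the conditional mean energy by at most $C\ell$. A localized cutset would make this change nearly Gaussian with standard deviation of order $\ell$, which is impossible. This is the argument of Aizenman and Wehr~\cite{AW}; see~\cite{DHP,DEHP} for quantitative versions in other models. The influences are therefore small, and hypercontractivity applies as in~\cite{BKS,Talagrand}.

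\emph{Step 3 (Section~\ref{sec:coalescence}).} Cutsets have overhangs, so the pairing in~\eqref{eq:concave} has no sign. We regard all the $\partial U_k$ as the level surfaces of one function and take a local limit. If coalescence fails, the limit is a nontrivial stationary family of surfaces, which is asymptotically flat by the ergodic theorem. A stationary maximal flow fixes its orientation, like the calibrations used in periodic media~\cite{CGN}. At large scales the pairing then has a strict sign, contradicting Steps~1 and~2.

\emph{Step 4 (Section~\ref{sec:real}).} For real-valued surfaces, we also take $A$ to be the generator of vertical translations. This gives an exact formula for the variance of the energy difference in terms of the sites where the gap is of order one. A shear estimate, as in~\cite{DEHP}, bounds the number of these sites and gives the polynomial rate.

Gaussian integration by parts was used to identify the variance of the KPZ equation by Gu and Komorowski~\cite{GK}. For planar passage times, unrefereed drafts report cube-root fluctuations by a comparison of two sources, and convergence to the directed landscape; see the accounts in~\cite{Spece,KSZ}. Comparing two nearby minimizers is our theme as well, but we use no result from these drafts.

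\subsection{What is not proved}

We do not improve the fluctuation exponent of passage times, and we do not answer Kesten's question on the lattice, which is discussed in~\cite{AB}. Our arguments use the ordering of hypersurfaces, so they say nothing about geodesics in dimension three. Theorem~\ref{thm:cut} has no rate, and we do not expect the exponent in Theorem~\ref{thm:real} to be sharp.

\subsection{Notation and conventions}

The constants $c,C>0$ depend only on the model, including the slope, and may change from line to line. A \emph{cube} is a translate of $\{1,\dots,\ell\}^D$. For odd $n$, we write $nQ$ for the concentric cube of side $n\ell$. The \emph{grid} of side $\ell$ is the partition of $\Z^D$ into the translates of $\{1,\dots,\ell\}^D$ by $\ell\Z^D$. Distances between sites are in the maximum norm. The edge $e=\{x,x+\be_j\}$ has \emph{base} $x$, and $\nabla_eu\coloneqq u(x+\be_j)-u(x)$. We write $\xi_Q$ for the variables of the edges with base in $Q$.

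\section{Preliminaries}\label{sec:prelim}

This section contains the three probabilistic tools that the two models share. The first allows a small failure of concavity.

\begin{lemma}\label{lem:anti}
Let $\xi$ be a standard Gaussian vector in $\R^N$, let $F$ and $G$ be $C^2$ with bounded first and second derivatives, and let $A$ be antisymmetric. Suppose that $\nabla^2F=D-P$, where $D$ is symmetric and $P$ is positive semidefinite. Then
\begin{equation*}
\E[\langle\nabla G,A\nabla F\rangle]^2\le\Var[G]\;\E\Bigl[|A\nabla F|^2+\|A\|^2\bigl(\tr D^2+2\|D\|\tr P\bigr)\Bigr]\,.
\end{equation*}
\end{lemma}

\begin{proof}
The field $A\nabla F$ has divergence $\tr(A\nabla^2F)=0$, so its Gaussian divergence is $X\coloneqq\langle\xi,A\nabla F\rangle$. Integration by parts~\cite[Section~1.3]{Nualart} gives
\begin{equation*}
\E[X]=0\,,\qquad\E[GX]=\E[\langle\nabla G,A\nabla F\rangle]\,,\qquad\E[X^2]=\E\bigl[|A\nabla F|^2+\tr\bigl((A\nabla^2F)^2\bigr)\bigr]\,.
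\end{equation*}
The last trace equals $\tr(ADAD)-2\tr(ADAP)+\tr(APAP)$. The first two terms are at most $\|A\|^2\tr D^2$ and $2\|A\|^2\|D\|\tr P$. The third is the trace of the square of the antisymmetric matrix $P^{1/2}AP^{1/2}$, so it is nonpositive. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

With $D=0$ we obtain~\eqref{eq:concave}. That inequality extends to Lipschitz functions $F$ and $G$ of a white noise, with $F$ concave and $A$ a bounded antisymmetric operator. To see this, condition on finitely many coordinates, compress $A$ to these coordinates, and apply the Ornstein--Uhlenbeck semigroup for a short time. These operations preserve concavity, and the approximations converge in $L^2$ together with their gradients.

The second tool is a form of the argument of Aizenman and Wehr~\cite{AW}.

\begin{lemma}\label{lem:AW}
Let $Y$ be a centered function of finitely many of the independent variables $(\xi_x)_{x\in\Z^D}$, with $\E[Y^2]\le N$, and let $Y_Q\coloneqq\E[Y\mid\xi_Q]$. Let $\alpha,C_0>0$, and let $\mathcal G$ be a family of cubes. Suppose that, for every $Q\in\mathcal G$ of side $\ell$ and every divisor $K$ of $\ell$,
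\begin{equation}\label{eq:AW}
Y_Q\le C_0\ell^\alpha\qquad\text{and}\qquad\sum_{Q'}\E[|Y_{Q'}|^3]\le C_0\ell^{3\alpha}/K\,,
\end{equation}
where $Q'$ ranges over the $K^D$ cubes of side $\ell/K$ that partition $Q$. Then, for every $\delta\in(0,1)$, there is an integer $\ell$ with $2\le\ell\le\ell_0(\delta,C_0)$ such that at most $\delta N\ell^{-2\alpha}$ cubes $Q\in\mathcal G$ of the grid of side $\ell$ satisfy
\begin{equation}\label{eq:heavy}
\sum_{x\in Q}\E[Y_{\{x\}}^2]\ge\delta\ell^{2\alpha}\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $2p$ be the probability that a standard Gaussian exceeds $(C_0+1)\delta^{-1/2}$, and let $K\ge2$ be large, depending on $\delta$ and $C_0$. Let $s_j$ be the sum of $\E[Y_Q^2]$ over the grid of side $K^j$. By independence, $s_0\le s_1\le\dots\le N$. Hence $s_{j+1}-s_j\le p\delta N$ for some $j\le1/(p\delta)$. Let $\ell\coloneqq K^{j+1}$ and $Z_Q\coloneqq\sum_{Q'}Y_{Q'}$, so that
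\begin{equation*}
\sum_Q\E[(Y_Q-Z_Q)^2]=s_{j+1}-s_j\le p\delta N\,,
\end{equation*}
where the sum is over the grid of side $\ell$. If $Q\in\mathcal G$ satisfies~\eqref{eq:heavy}, then $Z_Q$ is a sum of independent centered variables with total variance at least $\delta\ell^{2\alpha}$. By~\eqref{eq:AW} and the Berry--Esseen theorem,
\begin{equation*}
\Pp[Z_Q\ge(C_0+1)\ell^\alpha]\ge2p-CC_0\delta^{-3/2}/K\ge p\,.
\end{equation*}
Since $Y_Q\le C_0\ell^\alpha$, such a cube contributes at least $p\ell^{2\alpha}$ to the sum.
\end{proof}

The third tool is hypercontractivity. Let $\xi^t\coloneqq\exp(-t)\xi+(1-\exp(-2t))^{1/2}\xi'$, where $\xi'$ is an independent copy of $\xi$. For a Lipschitz function $F$,
\begin{equation}\label{eq:cov}
\Var[F]=\int_0^\infty\exp(-t)\,\E[\langle\nabla F(\xi),\nabla F(\xi^t)\rangle]\,dt\,;
\end{equation}
see~\cite{Chatterjee}. In particular, $\Var[F]\le\E[|\nabla F|^2]$, which is the Poincar\'e inequality. For an event $E$ of probability $p$, Nelson's inequality gives $\Pp[\xi\in E,\ \xi^t\in E]\le p^{1+\tanh(t/2)}$, so
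\begin{equation}\label{eq:hyper}
\int_0^\infty\exp(-t)\,\Pp[\xi\in E,\ \xi^t\in E]\,dt\le\frac{Cp}{\log(2/p)}\,.
\end{equation}

\section{Energy fluctuations of the cutset}\label{sec:variance}

We first record the basic properties of the minimizers. Comparison with $\{\lambda\le k\}$ shows that only sets with $|\partial U|\le CL^2$ matter. Consider a horizontal layer above all points of $\{\lambda\le k\}$ in or next to $\cC$. If it meets $U\cap\cC$, it contains an edge of $\partial U$. If it does not, deleting the part of $U\cap\cC$ above it can only lower the energy. The same holds for the complement of $U$ below the plane. Hence the minimum may be taken over a finite deterministic family $\mathcal U_k$ of sets, which have $|\partial U|\le CL^2$ and agree with $\{\lambda\le k\}$ where $|\lambda-k|\ge CL^2$.

The minimizer is almost surely unique, since the capacities have a density. With $b_e\coloneqq\psi'(\xi_e)$, we have almost surely
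\begin{equation}\label{eq:gradient}
\partial F_k/\partial\xi_e=b_e\mathbf 1_{\{e\in\partial U_k\}}\,.
\end{equation}
The energies of $U\cap U'$ and $U\cup U'$ add up to at most those of $U$ and $U'$. By uniqueness, $U_k\subseteq U_{k+1}$. Translating the capacities vertically by one unit replaces each $U_k$ by a translate of $U_{k+1}$ or $U_{k-1}$; we call this \emph{vertical invariance}.

The next lemma gives the usual density estimates for minimal surfaces.

\begin{lemma}\label{lem:density}
Let $Q$ be a cube of side $\ell$, and let $k\in\Z$. If $Q\subset\cC$, then at most $C\ell^2$ edges of $\partial U_k$ lie in $Q$. If $5Q\subset\cC$ and an edge of $\partial U_k$ lies in $3Q$, then at least $c\ell^2$ edges of $\partial U_k$ lie in $5Q$.
\end{lemma}

\begin{proof}
For the first bound, compare $U_k$ with $U_k\cup Q$. For the second, let $x\in U_k\cap3Q$, and let $W_r$ be the set of points of $U_k$ within distance $r\le\ell$ of $x$. Comparison with $U_k\setminus W_r$ shows that the edges from $W_r$ to the complement of $U_k$ have no more capacity than the edges from $W_r$ to $U_k\setminus W_r$. The isoperimetric inequality then gives $|W_r|^{2/3}\le C(|W_{r+1}|-|W_r|)$, so $|W_\ell|\ge c\ell^3$. The same holds for the complement of $U_k$. We conclude by the isoperimetric inequality in the cube $5Q$.
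\end{proof}

For a set $I$ of sites, we write $\Pp_I$, $\E_I$ and $\Var_I$ for integration over $\xi_I$ with the other variables fixed.

\begin{proposition}\label{prop:variance}
For large $L$, there is a square cylinder $I\subset\cC$, obtained by removing the sites within distance $j$ of $\cC^c$ for some $j\in[L^{1/2},2L^{1/2}]$, such that $\E[\Var_I[F_k]]=o(L^2)$ for every $k$.
\end{proposition}

\begin{proof}
By vertical invariance we may take $k=0$, and we write $F$ and $U$ for $F_0$ and $U_0$. The \emph{collar} is the set of sites of $I$ within distance $L^{1/4}$ of $I^c$. Each site is in the collar for at most $L^{1/4}$ values of $j$. We may therefore fix $j$ so that
\begin{equation}\label{eq:collar}
\E\bigl[|\{e\in\partial U:\text{the base of $e$ is in the collar}\}|\bigr]=o(L^2)\,.
\end{equation}
Fix the variables outside $I$; all the bounds in Steps~1--3 are uniform in them. Let
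\begin{equation*}
p_e\coloneqq\Pp_I[e\in\partial U]\qquad\text{and}\qquad q_e\coloneqq\E_I[b_e\mathbf 1_{\{e\in\partial U\}}]\,.
\end{equation*}

\emph{Step 1.} Fix $i\in\{1,2,3\}$. Let $\widetilde\xi$ be obtained by moving the variables with base in $I$ by $\be_i$, cyclically if $i\ne3$, and let $Y\coloneqq F(\widetilde\xi)-F(\xi)$. Then $\E_I[Y]=0$ and, by the Poincar\'e inequality, $\E_I[Y^2]\le CL^2$. We show that, for every cube $Q$ of side $\ell$ with $5Q\subset I$,
\begin{equation}\label{eq:shift}
|Y_Q|\le C\ell\,,\qquad\text{where }Y_Q\coloneqq\E_I[Y\mid\xi_Q]\,.
\end{equation}
For $1\le n\le\ell$, let $Q_n$ be the set of sites within distance $n$ of $Q$. Let $\xi^{(n)}$ be obtained from $\xi$ by moving the variables with base in $Q_n$ cyclically by $\be_i$. Given $\xi_Q$, the fields $\xi^{(n)}$ and $\widetilde\xi$ have the same law.

We test $F(\xi^{(n)})$ with the set $U^{(n)}$ that equals $U+\be_i$ in $Q_n$ and $U$ elsewhere. Away from the boundary of $Q_n$, the edges of $\partial U^{(n)}$ correspond to distinct edges of $\partial U$ with the same capacities. Each remaining edge of $\partial U^{(n)}$ is within bounded distance of an edge of $\partial U$. Hence $F(\xi^{(n)})-F(\xi)$ is at most $C$ times the number of edges of $\partial U$ within bounded distance of the boundary of $Q_n$. By Lemma~\ref{lem:density}, these numbers add up over $n$ to at most $C\ell^2$. Averaging over $n$ and conditioning on $\xi_Q$ gives $Y_Q\le C\ell$. The same argument for $\widetilde\xi$, the cube $Q+\be_i$ and the direction $-\be_i$ gives $-Y_Q\le C\ell$.

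\emph{Step 2.} We show that
\begin{equation}\label{eq:flat}
\sum_e(q_{e+\be_i}-q_e)^2=o(L^2)\,,
\end{equation}
where the sum is over the edges with base at distance at least $L^{1/4}/2$ from $I^c$. Let $\mathcal G$ be the family of cubes with $5Q\subset I$. By~\eqref{eq:shift},
\begin{equation*}
\sum_{Q'}\E_I[|Y_{Q'}|^3]\le\frac{C\ell}K\sum_{Q'}\E_I[Y_{Q'}^2]\le\frac{C\ell}K\E_I[Y_Q^2]\le\frac{C\ell^3}K\,,
\end{equation*}
so Lemma~\ref{lem:AW} applies with $\alpha=1$ and $N=CL^2$. Fix $\delta$, and let $\ell$ be given by that lemma. For large $L$, the cubes of $\mathcal G$ in the grid of side $\ell$ cover the bases of the edges in~\eqref{eq:flat}.

For such a cube, let $m_Q$ be the sum of $(q_{e+\be_i}-q_e)^2$ over the edges with base in $Q$. Let $h_Q$ be the $\Pp_I$-probability that an edge of $\partial U$ lies in $3Q$. Integration by parts and~\eqref{eq:gradient} give $\E_I[Y\xi_e]=q_{e+\be_i}-q_e$, so $m_Q$ is at most the left side of~\eqref{eq:heavy}. The two parts of Lemma~\ref{lem:density} give
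\begin{equation*}
m_Q\le C\ell^2h_Q^2\qquad\text{and}\qquad\sum_Qh_Q\le CL^2\ell^{-2}\,.
\end{equation*}
The cubes satisfying~\eqref{eq:heavy} therefore contribute at most $C\delta L^2$ to $\sum_Qm_Q$. Every other cube has $m_Q\le\min\{\delta\ell^2,C\ell^2h_Q^2\}\le C\delta^{1/2}\ell^2h_Q$. Hence $\sum_Qm_Q\le C\delta^{1/2}L^2$, which proves~\eqref{eq:flat}.

\emph{Step 3.} Fix $\varepsilon>0$. We show that only $o(L^2)$ edges with base in $I$, outside the collar, have $p_e\ge\varepsilon$. Since $\psi'$ is positive and continuous, such an edge has $q_e\ge\gamma$ for some $\gamma(\varepsilon)>0$. By Lemma~\ref{lem:density}, the sum of $q$ over the edges in a cube of side $n$ is at most $Cn^2$. Hence, for some $n=n(\varepsilon)$, there is a translate $f$ of $e$ within distance $n$ with $q_f\le\gamma/2$. Between $e$ and $f$, some term of~\eqref{eq:flat}, for some $i$, is at least $(\gamma/6n)^2$. Each term is used by at most $Cn^3$ edges, so the claim follows.

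Finally, \eqref{eq:cov}, \eqref{eq:hyper} and~\eqref{eq:gradient} give $\Var_I[F]\le C\sum_ep_e/\log(2/p_e)$, where the sum is over the edges with base in $I$. The edges with $p_e<\varepsilon$ contribute at most $CL^2/\log(2/\varepsilon)$. The others contribute $o(L^2)$ in expectation, by Step~3 and~\eqref{eq:collar}. We conclude by letting $\varepsilon\to0$.
\end{proof}

\section{Coalescence of cutsets}\label{sec:coalescence}

In this section we prove Theorem~\ref{thm:cut}. We describe all the minimizers by the function
\begin{equation*}
u(x)\coloneqq\min\{k:x\in U_k\}\,.
\end{equation*}
It satisfies $|u-\lambda|\le CL^2$ in $\cC$ and $|u-\lambda|\le1$ elsewhere. For $e=\{x,x'\}$, let $J_e$ be the set of integers $k$ with $\min\{u(x),u(x')\}\le k<\max\{u(x),u(x')\}$. Then $|J_e|=|\nabla_eu|$, and an edge $e$ meeting $\cC$ is in $\partial U_k$ if and only if $k\in J_e$.

Let $\cE$ be the set of edges that meet $\cC$ and have their base at height zero. By vertical invariance, summing over the vertical translates of an edge is the same, in expectation, as summing over the levels. Since $J_e$ is an interval, this gives
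\begin{equation}\label{eq:transport}
\E[F_0]=\sum_{e\in\cE}\E[c_e|\nabla_eu|]\qquad\text{and}\qquad\E[|\partial U_0\triangle\partial U_1|]=2\sum_{e\in\cE}\Pp[\nabla_eu\ne0]\,.
\end{equation}
Fix a sequence of lengths $L$ along which $L^{-2}\E[|\partial U_0\triangle\partial U_1|]$ tends to its upper limit and $L^{-2}\E[F_0]$ tends to some $\nu$. We pass to further subsequences as needed.

A \emph{flow} is a function $\sigma$ on the edges, oriented away from their bases, that has zero divergence and satisfies $|\sigma_e|\le c_e$. The next lemma provides a flow that is asymptotically maximal.

\begin{lemma}\label{lem:flow}
There is a flow $\sigma$ on $\Z^3$, which is a translation-equivariant function of $\xi$, whose mean $\bar\sigma\coloneqq(\E[\sigma_{\{0,\be_j\}}])_{j\le3}$ satisfies $\bar\sigma\cdot\nabla\lambda\ge\nu$.
\end{lemma}

\begin{proof}
Let $B\coloneqq\{1,\dots,L\}^2\times\{1,\dots,L^3\}$. The sums in this proof are over the edges meeting $B$. By the coarea formula and the minimality of each $U_k$, the function $u$ minimizes $\sum_ec_e|\nabla_ev|$ among the real functions $v$ equal to $u$ off $B$. The optimality condition for this convex problem gives numbers $\sigma^L_e\in[-c_e,c_e]$, with zero divergence in $B$, such that $\sigma_e^L\nabla_eu=c_e|\nabla_eu|$. We take the choice of least Euclidean norm.

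Summation by parts gives $|\sum_e\sigma^L_e\nabla_e(u-\lambda)|\le CL^4$. Hence, by~\eqref{eq:transport},
\begin{equation*}
|B|^{-1}\sum_e\E[\sigma^L_e]\nabla_e\lambda\ge L^{-2}\E[F_0]-C/L\,.
\end{equation*}
View $(\xi,\sigma^L)$ from a uniform point of $B$, and take a subsequential limit in law. This gives a stationary pair $(\xi,\sigma')$, where $\sigma'$ is a flow whose mean satisfies the stated inequality. Then $\sigma\coloneqq\E[\sigma'\mid\xi]$ is a flow with the same mean.
\end{proof}

We now view $(\xi,\sigma,u)$ from a uniform point of $\{1,\dots,L\}^2\times\{0\}$, subtracting from $u$ its value at that point. By~\eqref{eq:transport} these laws are tight. We keep the same letters for a subsequential limit. In the limit, $u(0)=0$, the field $(\xi,\sigma,\nabla u)$ is stationary under $\Z^3$, and $\E[|\nabla_eu|]<\infty$. The pair $(\xi,\sigma)$ has its original law, so it is ergodic. By~\eqref{eq:transport}, it suffices to prove that $\nabla u=0$ almost surely.

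\begin{lemma}\label{lem:limit}
The limit has the following properties.
\begin{enumerate}
\item For every $k$, each cube of side $\ell$ contains at most $C\ell^2$ edges $e$ with $k\in J_e$.
\item $\sigma_e\nabla_eu=c_e|\nabla_eu|$ for every edge $e$.
\item For all edges $e,f$ and every odd, finitely supported function $\theta:\Z\to\R$,
\begin{equation}\label{eq:symmetry}
\E\Bigl[b_eb_f\sum_{k\in J_e}\sum_{l\in J_f}\theta(l-k)\Bigr]=0\,.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The first property follows from Lemma~\ref{lem:density}. We prove the other two by working at finite $L$.

The function $u-\lambda$ is bounded and is vertically stationary jointly with $\sigma$. Summation by parts therefore leaves only the terms on the sides of $\cC$, so $|\sum_{e\in\cE}\E[\sigma_e\nabla_e(u-\lambda)]|\le CL$. By~\eqref{eq:transport} and Lemma~\ref{lem:flow},
\begin{equation*}
\sum_{e\in\cE}\E\bigl[c_e|\nabla_eu|-\sigma_e\nabla_eu\bigr]\le\E[F_0]-\nu L^2+CL=o(L^2)\,.
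\end{equation*}
Since each integrand is nonnegative, this proves the second property.

The third property is trivial for $e=f$, so let $e\ne f$, and fix $m\in\Z$. Let $I$ be as in Proposition~\ref{prop:variance}. Let $A$ be the matrix with entry $1$ at $(e+x,f+x)$ and entry $-1$ at $(f+x,e+x)$, for every $x$ such that both edges have their base in $I$, and with all other entries zero. Then $\|A\|\le2$. We claim that
\begin{equation}\label{eq:pairing}
\E[\langle\nabla F_m,A\nabla F_0\rangle]=o(L^2)\,.
\end{equation}
Fix the variables outside $I$, and approximate $F_k$ by
\begin{equation*}
F_k^\beta\coloneqq-\beta^{-1}\log\sum_{U\in\mathcal U_k}\exp\Bigl(-\beta\sum_{g\in\partial U}c_g\Bigr)\,,
\end{equation*}
which depends on finitely many variables. Let $\pi_g$ be the Gibbs probability that $g\in\partial U$ at level zero, so that $\sum_g\pi_g\le CL^2$. As a function of $\xi_I$, $F_0^\beta$ has gradient $(b_g\pi_g)_g$ and Hessian $D-P$. Here $D$ is diagonal with entries $\psi''(\xi_g)\pi_g$, and $P$ is $\beta$ times a covariance matrix. Thus $\|D\|\le C$, and $\tr D^2$ and $|A\nabla F_0^\beta|^2$ are at most $CL^2$. Integration by parts and the bound on $t\psi'(t)$ give
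\begin{equation*}
\E_I[\tr P]=\E_I\bigl[\tr D-\langle\xi_I,\nabla F_0^\beta\rangle\bigr]\le CL^2\,,
\end{equation*}
uniformly in $\beta$. Applying Lemma~\ref{lem:anti} and letting $\beta\to\infty$, we obtain
\begin{equation*}
|\E_I[\langle\nabla F_m,A\nabla F_0\rangle]|\le CL\Var_I[F_m]^{1/2}\,.
\end{equation*}
Proposition~\ref{prop:variance} now gives~\eqref{eq:pairing}.

Let $N_m(e,f)\coloneqq|J_e\cap(J_f-m)|$. By~\eqref{eq:gradient} and vertical invariance, the left side of~\eqref{eq:pairing} equals
\begin{equation*}
\sum_x\E\Bigl[b_{e+x}b_{f+x}\bigl(N_{-m}(e+x,f+x)-N_m(e+x,f+x)\bigr)\Bigr]\,,
\end{equation*}
where $x$ ranges over the $L^2+o(L^2)$ sites at height zero that occur in the definition of $A$. Since $J_e$ and $J_f$ are intervals, $|N_{-m}-N_m|\le2|m|$. The integrand is therefore a bounded continuous local function of $(\xi,\nabla u)$, and we may pass to the limit. This gives $\E[b_eb_f(N_m(e,f)-N_{-m}(e,f))]=0$. Multiplying by $\theta(m)$ and summing over $m>0$ proves~\eqref{eq:symmetry}.
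\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Let $\cI$ be the invariant $\sigma$-algebra of the limit. We use the ergodic theorem in the following form: if $(Z_y)_{y\in\Z^3}$ is stationary and integrable, then $r^{-3}\sum_yZ_y\delta_{y/r}$ converges vaguely, almost surely, to $\E[Z_0\mid\cI]$ times Lebesgue measure. We write $\sum^0_e$ for a sum over the three edges with base $0$.

\emph{Step 1.} We show that $u$ is asymptotically linear. By the ergodic theorem along a line, $u(n\be_j)/n$ converges in $L^1$ to some $p_j$ as $|n|\to\infty$. Shifting the field by $\be_i$ changes $u(n\be_j)$ by a variable that is bounded in $L^1$. Hence the vector $p=(p_1,p_2,p_3)$ is $\cI$-measurable. Moving along the three axes in turn gives
\begin{equation}\label{eq:linear}
\max_{|y|\le r}\E[|u(y)-p\cdot y|]=o(r)\,.
\end{equation}

\emph{Step 2.} We determine the orientation of $p$. Let $\chi$ be smooth and compactly supported, with integral one. Write $y_e$ for the base of $e$, and let $v(y)\coloneqq u(y)-p\cdot y$. Since $\sigma$ is bounded and has zero divergence, summation by parts and~\eqref{eq:linear} show that $r^{-3}\sum_e\chi(y_e/r)\sigma_e\nabla_ev\to0$ in $L^1$. The ergodic theorem, the ergodicity of $\sigma$ and Lemma~\ref{lem:limit}(2) then give
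\begin{equation}\label{eq:orientation}
\bar\sigma\cdot p=\E\Bigl[\sum\nolimits^0_ec_e|J_e|\Bigm|\cI\Bigr]\,.
\end{equation}
Let $\kappa\coloneqq\E[\sum^0_eb_e|J_e|\mid\cI]$. By~\eqref{eq:orientation}, we have $\bar\sigma\cdot p>0$ on the event $\{\kappa>0\}$.

\emph{Step 3.} We evaluate~\eqref{eq:symmetry} at a large scale. Fix an odd Lipschitz function $\theta:\R\to\R$ that is positive on $(0,1)$ and vanishes on $[1,\infty)$. With $|\cdot|$ the Euclidean norm, let
\begin{equation*}
W_r(k)\coloneqq r^{-3}\sum_{f:\,|y_f|\le r}\frac{\bar\sigma\cdot y_f}r\,b_f\sum_{l\in J_f}\theta\Bigl(\frac{l-k}r\Bigr)\,.
\end{equation*}
At most $2r+1$ levels $l$ contribute, and by Lemma~\ref{lem:limit}(1) each does so through at most $Cr^2$ edges. Hence $|W_r(k)|\le C$. By~\eqref{eq:symmetry},
\begin{equation}\label{eq:zero}
\E\Bigl[\sum\nolimits^0_eb_e\sum_{k\in J_e}W_r(k)\Bigr]=0\,.
\end{equation}
Let $e$ have base $0$. For $k\in J_e$ and $l\in J_f$, we have
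\begin{equation*}
\Bigl|\theta\Bigl(\frac{l-k}r\Bigr)-\theta\Bigl(\frac{p\cdot y_f}r\Bigr)\Bigr|\le C\min\Bigl\{1,\frac{|J_e|+|J_f|+|v(y_f)|}r\Bigr\}\,.
\end{equation*}
By~\eqref{eq:linear}, the right side tends to zero in probability, uniformly over $|y_f|\le r$. The variables $|J_f|$ are uniformly integrable, so replacing the first value of $\theta$ by the second changes $W_r(k)$ by $o(1)$ in $L^1$, uniformly in $k\in J_e$. By the ergodic theorem, $W_r(k)$ therefore converges in probability, uniformly in $k\in J_e$, to $\kappa\Theta(p)$, where
\begin{equation*}
\Theta(p)\coloneqq\int_{|y|\le1}(\bar\sigma\cdot y)\,\theta(p\cdot y)\,dy\,.
\end{equation*}
Dominated convergence in~\eqref{eq:zero} gives $\E[\kappa^2\Theta(p)]=0$. For $p\ne0$, symmetry about the axis of $p$ gives
\begin{equation*}
\Theta(p)=\frac{\bar\sigma\cdot p}{|p|^2}\int_{|y|\le1}(p\cdot y)\,\theta(p\cdot y)\,dy\,.
\end{equation*}
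By Step~2, this is positive on $\{\kappa>0\}$. Hence $\kappa=0$ almost surely. Since $b_e>0$, it follows that $\nabla u=0$.
\end{proof}

\section{Real-valued surfaces}\label{sec:real}

In this section we prove Theorem~\ref{thm:real}. Let $F^y$ be the energy of $\varphi^y$, and let $g^y_v\coloneqq\varphi^y_v-\varphi^0_v$. Since $V$ grows at least linearly and $\eta_v$ sublinearly, minimizers exist. They and their energies have all moments, because $\sup_t(|\eta_v(t)|-\varepsilon|t|)$ has all moments for every $\varepsilon>0$.

For a configuration $\varphi$, define $h_\varphi\in L^2(\Lambda\times\R)$ by $h_\varphi(v,s)\coloneqq\rho(\varphi_v-s)$. Then
\begin{equation*}
\sum_v\eta_v(\varphi_v)=\xi(h_\varphi)\qquad\text{and}\qquad\langle h_\varphi,h_{\varphi'}\rangle=\sum_vR(\varphi_v-\varphi'_v)\,.
\end{equation*}
Thus $F^y$ is a concave Lipschitz function of the noise, and every minimizer $\varphi$ gives a supergradient $h_\varphi$. Such a function is almost surely differentiable along a countable dense set of directions. Hence, for each $y$, the minimizer is almost surely unique and $\nabla F^y=h_{\varphi^y}$.

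By the convexity of $V$, replacing two configurations by their minimum and maximum does not increase the sum of their energies. Hence $g^y_v\ge0$ for $y\ge0$. By the stationarity of the $\eta_v$, the process $(\varphi^y-y,F^y)$ is stationary in $y$. In particular, $\E[g^y_v]=y$.

The next proposition reduces coalescence to a variance bound, in every dimension.

\begin{proposition}\label{prop:reduction}
We have $\Delta_L\le C\bigl(L^{-d}\Var[F^1-F^0]\bigr)^{1/3}$.
\end{proposition}

\begin{proof}
For $r\ge1$, let $\omega(t)\coloneqq\operatorname{sgn}(t)\mathbf 1_{\{|t|\le r+1\}}$, and let $A$ be the bounded antisymmetric operator
\begin{equation*}
(Ah)(v,s)\coloneqq\int\omega(t)h(v,s-t)\,dt\,.
\end{equation*}
By Young's inequality, $|Ah_\varphi|^2\le CrL^d$. Moreover,
\begin{equation*}
\langle\nabla F^1-\nabla F^0,A\nabla F^0\rangle=\sum_vS(g^1_v)\,,\qquad S(t)\coloneqq\int_0^{r+1}\bigl(R(t-s)-R(t+s)\bigr)\,ds\,.
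\end{equation*}
Since $R$ is even and nonincreasing on $[0,\infty)$, we have $S\ge0$ on $[0,\infty)$. For $0\le t\le r$, we have $S(t)=\int_{-t}^tR\ge c\min\{1,t\}$. Hence~\eqref{eq:concave} and the bound $\Pp[g^1_v>r]\le1/r$ give
\begin{equation*}
\Delta_L\le Cr^{1/2}\bigl(L^{-d}\Var[F^1-F^0]\bigr)^{1/2}+1/r\,.
\end{equation*}
We conclude by optimizing over $r$ and using $\Delta_L\le1$.
\end{proof}

To bound the variance, we translate the noise at each site by a different amount. For $\zeta:\Z^d\to\R$ vanishing off $\Lambda$, let $\mathcal D(\zeta)\coloneqq\sum_e(\nabla_e\zeta)^2$, and let $|\zeta|$ be the number of sites in its support. Let $F_\zeta(t)$ be $F^0$ computed with $\eta_v(\cdot+t\zeta_v)$ in place of $\eta_v$. This is a stationary process in $t$, and $F_{\mathbf 1_\Lambda}(t)=F^t$. The substitution $\varphi\mapsto\varphi-t\zeta$ moves the dependence on $t$ into the gradient term. Since $V''$ is bounded,
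\begin{equation}\label{eq:semiconcave}
t\mapsto F_\zeta(t)-C\mathcal D(\zeta)t^2\quad\text{is concave.}
\end{equation}

\begin{lemma}\label{lem:translation}
The derivative $X_\zeta\coloneqq F_\zeta'(0)$ exists almost surely and in $L^2$. It has mean zero given the noise off the support of $\zeta$. Moreover, for $y\ge0$,
\begin{equation}\label{eq:translation}
\E[X_\zeta^2]\le C\mathcal D(\zeta)|\zeta|^{1/2}\qquad\text{and}\qquad\E[F^yX_\zeta]=\sum_v\zeta_v\,\E[|R'(g^y_v)|]\,.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:semiconcave}, $F_\zeta$ is differentiable off a countable set, so by stationarity it is almost surely differentiable at zero. By~\eqref{eq:semiconcave} again, for $t>0$, the difference quotients at zero with increments of size at most $t$ are bounded in absolute value by
\begin{equation*}
C\mathcal D(\zeta)t+t^{-1}\max_\pm|F_\zeta(\pm t)-F_\zeta(0)|\,.
\end{equation*}
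This gives convergence in $L^2$. Given the noise off the support of $\zeta$, the law of $F_\zeta(t)$ does not depend on $t$, and its variance is at most $R(0)|\zeta|$ by the Poincar\'e inequality. Hence $X_\zeta$ has conditional mean zero, and
\begin{equation*}
\E[X_\zeta^2]^{1/2}\le C\mathcal D(\zeta)t+C|\zeta|^{1/2}/t\,.
\end{equation*}
Optimizing over $t$ gives the first bound in~\eqref{eq:translation}.

For the identity, expand $F^0=\sum_nI_n(f_n)$ and $F^y=\sum_nI_n(f_n^y)$ in Wiener chaos, with symmetric kernels. Let $(T_th)(v,s)\coloneqq h(v,s-t\zeta_v)$. This is a unitary group, with generator $B=-\zeta_v\partial_s$, and $F_\zeta(t)=\sum_nI_n(T_t^{\otimes n}f_n)$. The gradient $h_{\varphi^0}$ of $F^0$ lies in the domain of $B$, with $|Bh_{\varphi^0}|$ bounded. Hence $f_n$ lies in the domain of the operator $B_i$ that applies $B$ to its $i$th variable. The $n$th chaos of $X_\zeta$ is therefore $I_n(\sum_iB_if_n)$. By the symmetry of the kernels,
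\begin{equation*}
\E[F^yX_\zeta]=\sum_{n\ge1}n\cdot n!\,\langle f_n^y,B_1f_n\rangle=\E[\langle\nabla F^y,B\nabla F^0\rangle]=\sum_v\zeta_v\,\E[R'(-g^y_v)]\,.
\end{equation*}
Since $g^y_v\ge0$, we have $R'(-g^y_v)=|R'(g^y_v)|$.
\end{proof}

By stationarity, $\E[F^yF^t]$ is a function of $y-t$. Taking $\zeta=\mathbf 1_\Lambda$ in~\eqref{eq:translation} identifies its derivative, and we obtain the exact formula
\begin{equation}\label{eq:front}
\Var[F^y-F^0]=2\int_0^y\sum_{v\in\Lambda}\E[|R'(g^s_v)|]\,ds\,.
\end{equation}
Only the sites with $0<g^s_v<1$ contribute to it.

\begin{proof}[Proof of Theorem~\ref{thm:real} for $d\le3$]
Fix $s\ge0$. Let $k_u\coloneqq\E[|R'(g^s_u)|]$, and let $\ell_v$ be the distance from $v$ to $\Lambda^c$. For $v\in\Lambda$, we apply Lemma~\ref{lem:translation} with $\zeta_u\coloneqq(1-|u-v|_\infty/\ell_v)_+$. Then $|\zeta|\le C\ell_v^d$ and $\mathcal D(\zeta)\le C\ell_v^{d-2}$. Given the noise off the support of $\zeta$, the variable $X_\zeta$ is centered and $F^s$ has variance at most $C\ell_v^d$. The Cauchy--Schwarz inequality and~\eqref{eq:translation} therefore give
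\begin{equation*}
\ell_v^{-d}\sum_{u:\,|u-v|_\infty\le\ell_v/2}k_u\le C\ell_v^{-d}\,\ell_v^{d/2}\bigl(\ell_v^{d-2}\ell_v^{d/2}\bigr)^{1/2}=C\ell_v^{-(4-d)/4}\,.
\end{equation*}
We sum over $v$. Each $k_u$ receives a total weight of at least $c$ from the sites $v$ with $|u-v|_\infty\le\ell_u/3$. Hence
\begin{equation*}
\sum_uk_u\le C\sum_v\ell_v^{-(4-d)/4}\le CL^{d-(4-d)/4}\,.
\end{equation*}
The result follows from~\eqref{eq:front} and Proposition~\ref{prop:reduction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real} for $d=4$]
By Proposition~\ref{prop:reduction}, it suffices to show that $\Var[F^0]=o(L^4)$. Let $Y\coloneqq F^1+F^{-1}-2F^0$, and let $Y_Q$ be its conditional expectation given the noises $\xi_v$ with $v\in Q$. Let $Q$ have side $\ell$, with $3Q\subset\Lambda$. Choose $\zeta$ equal to one on $Q$ and supported in $3Q$, with $\mathcal D(\zeta)\le C\ell^2$. Given the noise in $Q$, the variables $F^{\pm1}$ and $F_\zeta(\pm1)$ have the same law, so~\eqref{eq:semiconcave} gives $Y_Q\le C\ell^2$.

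Each $Y_{Q'}$ is centered and has Lipschitz constant at most $C|Q'|^{1/2}$, so $\E[|Y_{Q'}|^3]\le C|Q'|^{3/2}$. Thus Lemma~\ref{lem:AW} applies with $\alpha=2$ and $N=CL^4$. Let $\varepsilon_v\coloneqq\E[Y_{\{v\}}^2]^{1/2}\le C$. The lemma gives $\sum_v\varepsilon_v^2\le C\delta L^4+C\ell_0L^3$ for every $\delta$, so
\begin{equation}\label{eq:four}
\sum_v\varepsilon_v^2=o(L^4)\,.
\end{equation}

Let $n_v(x)\coloneqq\E[R(\varphi^0_v-x)]\ge0$. Integration by parts gives
\begin{equation*}
|n_v(x+1)+n_v(x-1)-2n_v(x)|=|\E[Y\eta_v(x)]|\le C\varepsilon_v\,.
\end{equation*}
Also $\sum_{k\in\Z}n_v(x+k)\le C$. If this sequence has its maximum $m$ at $k=0$, then $n_v(x+k)\ge m-C\varepsilon_vk^2$. Summing over $k$ gives $m\le C\varepsilon_v^{1/3}$. Since $R$ is bounded below near zero,
\begin{equation*}
p_v\coloneqq\sup_x\Pp\bigl[\varphi^0_v\in[x,x+2]\bigr]\le C\varepsilon_v^{1/3}\,.
\end{equation*}
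Finally, $R(t-t')\le R(0)\sum_{k\in\Z}\mathbf 1_{\{t,t'\in[k,k+2]\}}$. Hence~\eqref{eq:cov} and~\eqref{eq:hyper} give $\Var[F^0]\le C\sum_v1/\log(2/p_v)$, which is $o(L^4)$ by~\eqref{eq:four}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real} for $d\ge5$]
We first recover the localization proved in~\cite{DEHP}. For $V(t)=t^2/2$, we have $X_\zeta=-\sum_e\nabla_e\varphi^0\nabla_e\zeta$, which is linear in $\zeta$. Let $\Gamma$ be the Dirichlet Green function of $\Lambda$ with pole $v$, and let $\bar\tau$ be the harmonic extension of $\tau$. Then $X_\Gamma=\bar\tau_v-\varphi^0_v$. Since $\Gamma\le1$, we may write $\Gamma=\sum_{k\ge0}\zeta^k$, where
\begin{equation*}
\zeta^k\coloneqq\min\{\Gamma,2^{-k}\}-\min\{\Gamma,2^{-k-1}\}\,.
\end{equation*}
We have $\mathcal D(\zeta^k)\le\sum_e\nabla_e\zeta^k\nabla_e\Gamma=\zeta^k_v\le2^{-k}$. The decay of the Green function of $\Z^d$ gives $|\zeta^k|\le C2^{kd/(d-2)}$. By~\eqref{eq:translation},
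\begin{equation*}
\E[(\varphi^0_v-\bar\tau_v)^2]^{1/2}\le C\sum_{k\ge0}2^{-k(d-4)/(4d-8)}\le C\,.
\end{equation*}
Since $\varphi^y-y$ has the law of $\varphi^0$, there is an integer $y$, independent of $L$, $\tau$ and $v$, with $\Pp[g^y_v\ge1]\ge\frac12$. The gap $g^y_v$ is a sum of $y$ nonnegative variables, each with the law of $g^1_v$. Hence $\E[\min\{1,g^1_v\}]\ge1/(2y)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, \emph{Comm. Math. Phys.} 130 (1990).
\bibitem{AB} S. Armstrong and A. Bou-Rabee, Fluctuation bounds for rotationally invariant first-passage percolation, arXiv:2610.42124.
\bibitem{BGP} M. Bassan, S. Gilboa and R. Peled, Non-constant ground configurations in the disordered ferromagnet, arXiv:2309.06437.
\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, First passage percolation has sublinear distance variance, \emph{Ann. Probab.} 31 (2003).
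\bibitem{CGN} A. Chambolle, M. Goldman and M. Novaga, Plane-like minimizers and differentiability of the stable norm, \emph{J. Geom. Anal.} 24 (2014).
\bibitem{Chatterjee} S. Chatterjee, \emph{Superconcentration and Related Topics}, Springer, 2014.
\bibitem{DHP} P. Dario, M. Harel and R. Peled, Quantitative disorder effects in low-dimensional spin systems, \emph{Comm. Math. Phys.} 405 (2024).
\bibitem{DEHP} B. Dembin, D. Elboim, D. Hadas and R. Peled, Minimal surfaces in random environment, arXiv:2401.06768.
\bibitem{DEP} B. Dembin, D. Elboim and R. Peled, Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation, \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem{DG} B. Dembin and C. Garban, Superconcentration for minimal surfaces in first passage percolation and disordered Ising ferromagnets, \emph{Probab. Theory Related Fields} 190 (2024).
\bibitem{GK} Y. Gu and T. Komorowski, Another look at the Bal\'azs--Quastel--Sepp\"al\"ainen theorem, \emph{Trans. Amer. Math. Soc.} 376 (2023).
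\bibitem{Kesten} H. Kesten, Surfaces with minimal random weights and maximal flows: a higher dimensional version of first-passage percolation, \emph{Illinois J. Math.} 31 (1987).
\bibitem{KSZ} B. Ko{\l}odziejek, E. Sorensen and X. Zeng, KPZ and Edwards--Wilkinson scale fluctuation bounds for a generalized class of lattice growth models, arXiv:2612.24334.
\bibitem{LW} P. Le Doussal and K. J. Wiese, Size distributions of shocks and static avalanches from the functional renormalization group, \emph{Phys. Rev. E} 79 (2009).
\bibitem{LN} C. Licea and C. M. Newman, Geodesics in two-dimensional first-passage percolation, \emph{Ann. Probab.} 24 (1996).
\bibitem{Nualart} D. Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.
\bibitem{Spece} M. Spece, A strict inequality for the time constant of planar random metrics, with an application to proposed variance bounds of order $n^{2/3}$, arXiv:2612.45403.
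\bibitem{Talagrand} M. Talagrand, On Russo's approximate zero-one law, \emph{Ann. Probab.} 22 (1994).
\end{thebibliography}

\end{document}
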